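\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}

\newcommand{\reach}{\mathit{reach}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\lev}{\mathrm{lev}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cC}{\mathcal{C}}

\begin{document}

\title{\Large Polynomial Hardness of Temporal Network Optimization\\ Subject to Reachability}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A \emph{temporal network} is a graph whose edges carry time-labels and may be traversed only in increasing order of time. We study the \emph{temporal cost} of a graph $G$: the fewest labels that preserve all reachabilities of $G$ when the available time equals the diameter. Mertzios, Michail, and Spirakis proved that computing this cost is APX-hard. The best lower bounds since then are $\Omega(\log n)$ if $\mathrm{P}\neq\mathrm{NP}$, and $2^{\log^{1-\varepsilon}n}$ if NP has no quasi-polynomial algorithms. We prove that the temporal cost is \emph{NP-hard to approximate within $n^{1/40}$}, both on directed acyclic graphs and on undirected graphs. The main step is to show that \emph{Directed Steiner Forest} on $N$ vertices is NP-hard to approximate within $N^{1/25}$. The reduction starts from Exact Cover and does not use the PCP theorem. Finally, we show that on undirected graphs of large diameter, allowing $1+\varepsilon$ times as much time makes an $O(n^{1/k})$-approximation possible for every fixed $k$.
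\end{abstract}

\section{Introduction}

In a \emph{temporal network}, each link can be used only at certain moments. A message or a passenger then has to follow a \emph{journey}, that is, a path whose links are used at increasing times. Every activation of a link has a price, so a designer wants to connect everyone with few activations, and to do so before a deadline.

Mertzios, Michail, and Spirakis~\cite{MMS19} formalized this task. Given a (di)graph $G$ on $n$ vertices, we must assign time-labels to its edges so that there is a journey from $u$ to $v$ whenever $G$ has a path from $u$ to $v$. The shortest time span that allows this is the diameter $d(G)$. The least number of labels within that span is written $\kappa(G,\reach,d(G))$. They proved that computing it is APX-hard, even on digraphs with no directed cycle longer than 2, and they gave an algorithm whose approximation ratio is at most $n$. In this work we show that a polynomial ratio is unavoidable unless $\mathrm{P}=\mathrm{NP}$.

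To see where the difficulty lies, consider two vertices at distance exactly $d(G)$. A journey between them can never wait. Two such journeys therefore share a label only if they cross the same edge at the same step, and saving labels amounts to routing many pairs through few edges. This is the Directed Steiner Forest problem, and most of our effort goes into that problem.

Let us illustrate the reduction. Write each set of an Exact Cover instance as a polynomial, so that a cover is a subfamily whose sum is a given target. A path goes through the sets in order, takes or skips each one, and remembers the values of the current partial sum at two points $x$ and $y$. After each step it pays for one edge that names the value at $x$ and one that names the value at $y$. If a cover exists, one value per point and step is enough for all paths. On the other hand, a polynomial whose values were bought at a $\mu$ fraction of the points helps only a $\mu^2$ fraction of the pairs $(x,y)$. A cheap solution must thus rely on a short list of partial sums. This list can be followed step by step, and at the end it has to contain the target.

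The obstacle is that a path has no memory. When it crosses a shared edge that names the value at $x$, it loses the value at $y$. We therefore write the second value on the edge too, shifted by a \emph{mask} that depends on the pair being connected. Buying all shifted values raises the cost of the intended solution, but the masks force a matching expense on every other solution. A Behrend-type set of directions then ensures that each path uses the masks of its own pair.

\subsection{Related Work}

\noindent\textbf{Temporal Cost.} Klobas, Mertzios, Molter, and Spirakis~\cite{KMMS24} called the undirected problem Minimum Aged Labeling and proved it NP-complete. The closest earlier work is that of Carnevale, D'Angelo, and Olsen~\cite{CDO25}. They exclude a ratio of $c\log n$, for some $c>0$, unless $\mathrm{P}=\mathrm{NP}$, and a ratio of $2^{\log^{1-\varepsilon}n}$ unless $\mathrm{NP}\subseteq\mathrm{DTIME}(2^{\mathrm{polylog}\,n})$. Their bounds hold already for constant diameter, whereas our instances have polynomial diameter. They also give polynomial-ratio algorithms for longer time spans, e.g.~$O(\sqrt{n\log n})$ for the span $\lceil 3d(G)/2\rceil$. Hovav~\cite{Hov26} obtains a constant ratio for the span $(1+\varepsilon)d(G)$ in graphs of bounded doubling dimension.

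\smallskip
\noindent\textbf{Acyclic Graphs.} An exact algorithm for directed acyclic graphs (DAGs) from~\cite{KMMS24} is quoted in~\cite{Hov26} as applying to every span that is at least the diameter. The meaning of ``diameter'' matters here. If the span is at least the length of a \emph{longest path}, one label on each arc of the transitive reduction is optimal and the problem is easy. If the diameter is the \emph{largest finite distance}, as in~\cite{MMS19} and in this work, our result excludes such an algorithm unless $\mathrm{P}=\mathrm{NP}$.

\smallskip
\noindent\textbf{Directed Steiner Forest.} On $N$ vertices this problem has an $O(N^{2/3+\varepsilon})$-approximation~\cite{BBMRY13}. Dodis and Khanna~\cite{DK99} excluded the ratio $2^{\log^{1-\varepsilon}N}$ unless NP has quasi-polynomial algorithms. Bounds that are polynomial in the number of demands are known under stronger hypotheses~\cite{DM18,MRS21}; see~\cite{HLMT26} for a recent account. The reduction of~\cite{DK99} starts from Label Cover, whose polynomial hardness is a form of the sliding scale conjecture (cf.~\cite{DHK15}). To our knowledge, no polynomial lower bound was known under $\mathrm{P}\neq\mathrm{NP}$. We use long paths in place of Label Cover, and we prove nothing about that conjecture.

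\smallskip
\noindent\textbf{Techniques.} Growing a short list of candidates one coordinate at a time goes back to Goldreich and Levin~\cite{GL89}. Umans~\cite{Um99} used a decoding argument to prove polynomial hardness for the minimum satisfying assignment of a monotone circuit. Tables of evaluations of a polynomial that encodes the witness appear in the polynomial hardness results for lattice problems obtained in 2026 by OpenAI and by Hair and Sahai~\cite{HS26}. Hoppenworth, Long, Mahabadi, and Tarnawski~\cite{HLMT26} use a hidden polynomial and list recovery for a lower bound on \emph{online} Directed Steiner Forest. Forcing unique paths by convexity is a standard use of Behrend's construction~\cite{Be46}; see e.g.~\cite{He03,CE06}. Our use of time shifts resembles an example in~\cite{MMS19} where one edge is forced to carry every label. Our algorithm schedules the clusters of Thorup and Zwick~\cite{TZ05,TZ06}, whose hop bound is due to Huang and Pettie~\cite{HP19}.

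\subsection{Contribution}

In \S\ref{sec:prel} we give the definitions and the two external results that we use. The rest of the paper has two parts.

Part I is about static networks. In \S\ref{sec:dsf} we prove that Directed Steiner Forest is NP-hard to approximate within $N^{1/25}$, even on layered DAGs with costs 0 and 1 (Theorem~\ref{thm:dsf}).

Part II is about the temporal cost. In \S\ref{sec:hard} we prove our main result, Theorem~\ref{thm:main}: \emph{approximating $\kappa(G,\reach,d(G))$ within $n^{1/40}$ is NP-hard}. This holds for DAGs, for undirected graphs, and for strongly connected digraphs. Together with the algorithm of~\cite{MMS19}, it shows that the best polynomial-time ratio is $n^{\Theta(1)}$ if $\mathrm{P}\neq\mathrm{NP}$. In \S\ref{sec:approx} we show that the tight deadline is essential for undirected graphs: with the span $(1+\varepsilon)d(G)$ and a large enough diameter, $O(n^{1+1/k})$ labels suffice (Theorem~\ref{thm:approx}). In \S\ref{sec:conc} we list what remains open.

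\section{Preliminaries}\label{sec:prel}

\subsection{Temporal Graphs and Their Cost}

We follow the model of~\cite{MMS19}. A \emph{labeling} $\lambda$ of a (di)graph $G=(V,E)$ gives each edge $e$ a finite set $\lambda(e)\subseteq\mathbb{N}$. Its \emph{size} is $|\lambda|=\sum_e|\lambda(e)|$, and its \emph{age} is one more than the difference between its largest and smallest labels. A \emph{journey} is a path together with a strictly increasing choice of one label from each of its edges. A walk with such a choice of labels contains a journey between its ends. The \emph{diameter} $d(G)$ is the largest finite distance in $G$.

\begin{definition}
A labeling \emph{preserves the reachabilities} of $G$ if it has a journey from $u$ to $v$ whenever $G$ has a path from $u$ to $v$. The \emph{temporal cost} $\kappa(G,\reach,\alpha)$ is the least size of such a labeling of age at most $\alpha$.
\end{definition}

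After a shift, a labeling of age at most $\alpha$ uses only labels in $\{1,\ldots,\alpha\}$. We always assume this.

\subsection{Further Definitions}

An instance of \emph{Directed Steiner Forest} is a digraph with nonnegative arc costs and a set of ordered vertex pairs, called \emph{demands}. A \emph{solution} is a set of arcs that contains an $s$-$t$ path for every demand $(s,t)$. We write $\OPT$ for the least cost of a solution.

An instance of \emph{Exact Cover} consists of a set $U\subseteq\{0,\ldots,\nu-1\}$ and subsets $X_1,\ldots,X_\nu$ of $U$. The question is whether some subfamily partitions $U$. This problem is NP-complete~\cite{Ka72}. By adding empty sets we may assume that $\nu$ exceeds any fixed constant.

We also use Weil's bound~\cite[Theorem 5.38]{LN97}. If $q$ is a prime and $f\in\F_q[Y]$ has degree $k$ with $1\le k<q$, then
\begin{equation}\label{eq:weil}
\Bigl|\sum_{u\in\F_q}\exp\bigl(2\pi\mathrm{i}f(u)/q\bigr)\Bigr|\le(k-1)\sqrt q .
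\end{equation}

\part*{Part I}

\section{Polynomial Hardness of Directed Steiner Forest}\label{sec:dsf}

Fix an instance of Exact Cover with $\nu$ sufficiently large. Put
\[
\delta=1/200,\qquad r=24/\delta=4800,\qquad \ell=2\nu+1,\qquad m=\nu^{r}.
\]
Let $q$ be a prime with $(\ell m)^r\le q\le2(\ell m)^r$, and let $\F=\F_q$. Then $q\ge\nu^{r^2}$ and $q=\nu^{O(1)}$, so $q$ can be found in polynomial time. Define polynomials over $\F$, all of degree less than $\nu$, by
\[
g_i(Y)=\sum_{e\in X_i}Y^e\quad(1\le i\le\nu),\qquad g(Y)=\sum_{e\in U}Y^e .
\]
As $q>\nu$, the sets indexed by $I$ partition $U$ if and only if $\sum_{i\in I}g_i=g$.

\subsection{A Rigid Set of Directions}

The first lemma is Behrend's construction~\cite{Be46} for sums of $\ell$ terms.

\begin{lemma}\label{lem:behrend}
We can compute in polynomial time a set $B\subseteq\F$ of density $\eta=|B|/q\ge\nu^{-4r}$ with the following property. If $b,b_1,\ldots,b_\ell\in B$ and $b_1+\cdots+b_\ell=\ell b$, then $b_1=\cdots=b_\ell=b$.
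\end{lemma}

\begin{proof}
The vectors in $\{0,\ldots,m-1\}^r$ have at most $rm^2$ different Euclidean norms. Take a largest class of equal norm and read its vectors as integers in base $\ell m$. Let $B$ be the set of these integers. Since $\nu$ is large,
\[
\eta\ge\frac{m^{r-2}}{2r(\ell m)^r}\ge\frac1{2r3^r\nu^{3r}}\ge\nu^{-4r}.
\]
Adding $\ell$ elements of $B$ causes no carries and gives an integer below $q$. So the equation in the statement holds for the digit vectors $\mathbf b,\mathbf b_1,\ldots,\mathbf b_\ell$. Their norms are equal, and hence
$\sum_j\|\mathbf b_j-\mathbf b\|^2=2\ell\|\mathbf b\|^2-2\langle\sum_j\mathbf b_j,\mathbf b\rangle=0$.
\end{proof}

A \emph{seed} is a tuple $\omega=(u,x,y,\xi,\zeta)\in\F^5$. We will use $x,y$ as evaluation points and $\xi,\zeta$ as masks. The \emph{direction} of the seed is
\[
v(\omega)=(u,\ u^2+x,\ u^3+y,\ u^4+\xi,\ u^5+\zeta)\in\F^5 .
\]

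\begin{lemma}\label{lem:directions}
\begin{enumerate}
\item[(a)] If $\omega,\omega_1,\ldots,\omega_\ell\in B^5$ and $\sum_jv(\omega_j)=\ell v(\omega)$, then $\omega_j=\omega$ for all $j$.
\item[(b)] Fix $x,y,\xi,\zeta\in\F$, and let $Z,Z'\subseteq\F^5$ have densities $f,f'$. For independent uniform $u\in\F$ and $p\in\F^5$,
\[
\Pr[\,p\in Z\text{ and }p+v(\omega)\in Z'\,]\le ff'+4q^{-1/2}\sqrt{ff'} .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By Lemma~\ref{lem:behrend} applied to the first coordinate, all the seeds have the same $u$. The powers of $u$ then cancel, and Lemma~\ref{lem:behrend} applies to each of the other coordinates.

(b) The probability equals
\[
\sum_\chi\overline{\widehat{1_Z}(\chi)}\ \widehat{1_{Z'}}(\chi)\ \E_u\,\chi(v(\omega)),
\]
where $\chi$ ranges over the additive characters of $\F^5$ and $\widehat{1_Z}(\chi)=\E_p\,1_Z(p)\overline{\chi(p)}$. The trivial character contributes $ff'$. A nonzero linear combination of the coordinates of $v(\omega)$ is a polynomial in $u$ of degree between 1 and 5. So (\ref{eq:weil}) gives $|\E_u\,\chi(v(\omega))|\le4q^{-1/2}$ for every other character. The Cauchy--Schwarz inequality and Parseval's identity finish the proof.
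\end{proof}

\subsection{The Network}

We construct a layered DAG $\cN$. It has a \emph{source} $s_p$ and a \emph{sink} $t_p$ for every $p\in\F^5$. It also has pairwise vertex-disjoint \emph{paid arcs} of cost 1,
\[
e(k,x,a,z,p)\qquad(1\le k\le2\nu,\quad x,a,z\in\F,\quad p\in\F^5).
\]
We call $k$ the \emph{stage} of this arc. The \emph{position} of $s_p$, of $t_p$, and of both ends of this arc is $p$.

For a seed $\omega=(u,x,y,\xi,\zeta)$, a position $p$, an index $1\le i\le\nu$, and $a,b\in\F$, we use the names
\begin{equation}\label{eq:arcs}
\begin{aligned}
e^{\omega,p}_{2i-1}(a,b)&=e\bigl(2i-1,\ x,\ a,\ b+\xi,\ p+(2i-1)v(\omega)\bigr),\\
e^{\omega,p}_{2i}(a,b)&=e\bigl(2i,\ y,\ b,\ a+\zeta,\ p+2i\,v(\omega)\bigr).
\end{aligned}
\end{equation}
Thus the first arc shows $a$ and masks $b$, and the second does the opposite. One paid arc may have many such names.

For every $\omega\in B^5$ and $p\in\F^5$ we add the following \emph{free arcs}, of cost 0. Here $\theta$ ranges over $\{0,1\}$ and $(a,b)$ over $\F^2$.
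\begin{enumerate}
\item An arc from $s_p$ to the tail of $e^{\omega,p}_1(\theta g_1(x),\theta g_1(y))$.
\item For $1\le i\le\nu$, an arc from the head of $e^{\omega,p}_{2i-1}(a,b)$ to the tail of $e^{\omega,p}_{2i}(a,b)$.
\item For $1\le i<\nu$, an arc from the head of $e^{\omega,p}_{2i}(a,b)$ to the tail of
\[
e^{\omega,p}_{2i+1}\bigl(a+\theta g_{i+1}(x),\ b+\theta g_{i+1}(y)\bigr).
\]
\item An arc from the head of $e^{\omega,p}_{2\nu}(g(x),g(y))$ to $t_{p+\ell v(\omega)}$.
\end{enumerate}
We keep one copy of any repeated arc. We also add the demand $(s_p,t_{p+\ell v(\omega)})$, which we call the demand of $(\omega,p)$.

The network has at most $6\nu q^8$ vertices, $2\nu q^8$ paid arcs, and at most $3\nu q^{12}$ free arcs. It can be built in polynomial time. Every source-to-sink path alternates between $\ell$ free arcs and $2\nu$ paid arcs.

\begin{lemma}\label{lem:paths}
The paths for the demand of $(\omega,p)$ are exactly those of the following form. Choose $\theta_1,\ldots,\theta_\nu\in\{0,1\}$ such that the partial sums $P_i=\sum_{j\le i}\theta_jg_j$ satisfy $P_\nu(x)=g(x)$ and $P_\nu(y)=g(y)$. Then use the paid arcs
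\[
e^{\omega,p}_{2i-1}(P_i(x),P_i(y))\quad\text{and}\quad e^{\omega,p}_{2i}(P_i(x),P_i(y))\qquad(1\le i\le\nu).
\]
\end{lemma}

\begin{proof}
Every such choice gives a path by construction. Conversely, take a path for the demand. A free arc added for $(\omega',p')$ changes the position by $v(\omega')$, and the total change along the path is $\ell v(\omega)$. By Lemma~\ref{lem:directions}(a), all its free arcs were added for the seed $\omega$. The $k$th of them therefore leaves position $p+(k-1)v(\omega)$, so it was added for $(\omega,p)$.

For fixed $\omega$, $p$, and $k$, the map $(a,b)\mapsto e^{\omega,p}_k(a,b)$ is injective. Hence the path leaves each paid arc with the same pair $(a,b)$ with which it entered. Rules 1--4 now give the stated form.
\end{proof}

\subsection{The Gap}

Fix a set $A$ of paid arcs. For $1\le i\le\nu$, let $A_i\subseteq\F^8$ be the set of tuples $(x,a,z,p)$ such that $A$ contains $e(2i-1,x,a,z,p)$ or $e(2i,x,a,z,p)$. For a polynomial $P$ put
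\[
H(P)=\{(x,P(x),z,p):x,z\in\F,\ p\in\F^5\},\qquad\mu_i(P)=\frac{|A_i\cap H(P)|}{q^7}.
\]
So $\mu_i(P)$ is the fraction of $H(P)$ that was bought at step $i$. The next lemma shows that the use one can make of $P$ is roughly quadratic in this fraction.

\begin{lemma}\label{lem:square}
Fix $i$ and $P$, and choose $(\omega,p)\in B^5\times\F^5$ uniformly. The probability that $A$ contains both $e^{\omega,p}_{2i-1}(P(x),P(y))$ and $e^{\omega,p}_{2i}(P(x),P(y))$ is at most
\[
\eta^{-5}\,\mu_i(P)\bigl(\mu_i(P)+4q^{-1/2}\bigr).
\]
\end{lemma}

\begin{proof}
The names (\ref{eq:arcs}) make sense for every $\omega\in\F^5$. We may therefore choose $\omega$ uniformly from $\F^5$, at the price of the factor $\eta^{-5}$.

Let $Z(x,z)=\{p:(x,P(x),z,p)\in A_i\}$, and let $f(x,z)$ be its density in $\F^5$. The average of $f$ over $\F^2$ is $\mu_i(P)$. The position $p'=p+(2i-1)v(\omega)$ is uniform and independent of $\omega$. If both arcs are in $A$, then
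\[
p'\in Z(x,P(y)+\xi)\qquad\text{and}\qquad p'+v(\omega)\in Z(y,P(x)+\zeta).
\]
Put $f_1=f(x,P(y)+\xi)$ and $f_2=f(y,P(x)+\zeta)$. Given $x,y,\xi,\zeta$, Lemma~\ref{lem:directions}(b) bounds the probability of this event by $f_1f_2+4q^{-1/2}\sqrt{f_1f_2}$.

The map $(x,y,\xi,\zeta)\mapsto(x,\,P(y)+\xi,\,y,\,P(x)+\zeta)$ is a bijection of $\F^4$. So $f_1$ and $f_2$ are independent, each with mean $\mu_i(P)$. It follows that $\E f_1f_2=\mu_i(P)^2$ and $\E\sqrt{f_1f_2}\le\mu_i(P)$.
\end{proof}

\begin{theorem}\label{thm:gap}
Let $C=2\nu q^7$ and $L=q^{1/3-\delta}$. If an exact cover exists, then $\cN$ has a solution of cost $C$. If $\cN$ has a solution of cost at most $LC$, then an exact cover exists.
\end{theorem}

\begin{proof}
Suppose first that $\sum_j\theta_jg_j=g$ with all $\theta_j\in\{0,1\}$, and let $P_i$ be the partial sums. Buy all free arcs. At stages $2i-1$ and $2i$, buy the $q^7$ paid arcs indexed by $H(P_i)$. The cost is $C$, and by Lemma~\ref{lem:paths} every demand has a path.

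\medskip
Now let $A$ be the set of paid arcs of a solution with $|A|\le LC$. Suppose for contradiction that there is no exact cover. Put $W=\lfloor q^{2/3-\delta}\rfloor$.

\smallskip
\noindent\emph{Short lists.} Let $\cL_0=\{0\}$. For $i=1,\ldots,\nu$, let
\[
\cC_i=\cL_{i-1}\cup\{P+g_i:P\in\cL_{i-1}\}.
\]
Let $\cL_i$ consist of the $W$ members of $\cC_i$ with the largest values of $\mu_i$, with ties broken arbitrarily. If $|\cC_i|\le W$, let $\cL_i=\cC_i$. These lists depend on $A$ but not on any particular demand. Each of their members is the sum of a subfamily of $g_1,\ldots,g_\nu$, so $g\notin\cL_\nu$.

Distinct polynomials $P,P'$ of degree less than $\nu$ agree at fewer than $\nu$ points, so $|H(P)\cap H(P')|\le\nu q^6$. We also have $|\cC_i|\le2W$ and $|A_i|\le LC$. Inclusion--exclusion gives
\begin{equation}\label{eq:sum}
\sum_{P\in\cC_i}\mu_i(P)\le\frac{|A_i|}{q^7}+\binom{2W}{2}\frac{\nu}{q}\le2\nu L+2\nu q^{1/3-2\delta}\le4\nu L .
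\end{equation}
In particular, every discarded polynomial $P\in\cC_i\setminus\cL_i$ satisfies
\begin{equation}\label{eq:small}
\mu_i(P)\le4\nu L/W\le8\nu q^{-1/3}.
\end{equation}

\smallskip
\noindent\emph{A random demand.} Choose $(\omega,p)\in B^5\times\F^5$ uniformly. The solution contains a path for its demand. Let $P_0=0,P_1,\ldots,P_\nu$ be the partial sums that Lemma~\ref{lem:paths} gives for this path. One of the following two cases occurs.

In the first case there is a least $i$ with $P_i\notin\cL_i$. Then $P_i\in\cC_i\setminus\cL_i$, and $A$ contains both arcs of Lemma~\ref{lem:square} for $P=P_i$. We take a union bound over $i$ and over the fixed sets $\cC_i\setminus\cL_i$. By (\ref{eq:sum}) and (\ref{eq:small}), this case has probability at most
\[
\eta^{-5}\sum_{i=1}^{\nu}\ \sum_{P\in\cC_i\setminus\cL_i}\mu_i(P)\bigl(\mu_i(P)+4q^{-1/2}\bigr)
\le\eta^{-5}\cdot\nu\cdot4\nu L\cdot12\nu q^{-1/3}=48\nu^3\eta^{-5}q^{-\delta}.
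\]

In the second case $P_\nu\in\cL_\nu$. Then $x$ is a root of one of the at most $W$ nonzero polynomials $P-g$ with $P\in\cL_\nu$. As $x$ is uniform in $B$, this case has probability at most $W\nu/(\eta q)\le\nu^3\eta^{-5}q^{-\delta}$.

The two probabilities add up to at most
\[
49\nu^3\eta^{-5}q^{-\delta}\le49\nu^{3+20r-\delta r^2}=49\nu^{3-4r}<1,
\]
which is a contradiction.
\end{proof}

\begin{theorem}[Hardness of Directed Steiner Forest]\label{thm:dsf}
Directed Steiner Forest on $N$ vertices is NP-hard to approximate within $N^{1/25}$, even on layered DAGs with costs 0 and 1.
\end{theorem}

\begin{proof}
If some demand of $\cN$ has no path, then there is no exact cover, and we can detect this in polynomial time. Otherwise, note that $N^{1/25}\le(6\nu)^{1/25}q^{8/25}\le L$. By Theorem~\ref{thm:gap}, an $N^{1/25}$-approximation of $\OPT$ is at most $LC$ exactly when an exact cover exists.
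\end{proof}

\part*{Part II}

\section{Computing the Temporal Cost}

\subsection{Hardness of Approximation}\label{sec:hard}

The temporal problem differs from Directed Steiner Forest in two ways: all labels cost the same, and every reachable pair is a demand. We deal with the first by turning paid arcs into long paths. We deal with the second by requiring the original demands at $q$ different time shifts, so that connecting all other pairs is cheap in comparison.

\subsubsection{Time Shifts}

As in the proof of Theorem~\ref{thm:dsf}, we assume that every demand of $\cN$ has a path. Delete the vertices of $\cN$ that lie on no source-to-sink path. This keeps all sources and sinks and does not change $\OPT$.

The \emph{core} is obtained from $\cN$ by replacing each paid arc with a path of $q^5$ edges. It is layered, and each of its source-to-sink paths has $D_0=2\nu q^5+2\nu+1$ edges. The \emph{level} of a core vertex is its distance from the sources. The level $\lev(e)$ of a core edge is the level of its head. Put
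\[
D=D_0+q+1 .
\]
Since $D_0$ and $q$ are odd, so is $D$.

For each source $s$ and each $1\le j\le q$, attach a new \emph{entry path} of $j$ edges from a new vertex $s^j$ to $s$. For each sink $t$ and each $1\le j\le q$, attach a new \emph{exit path} of $q+1-j$ edges from $t$ to a new vertex $t^j$. Call the resulting graph $G_0$. It has $O(\nu q^{13})$ edges. The $q^6$ vertices $s^j$ and the $q^6$ vertices $t^j$ are the \emph{entry terminals} and the \emph{exit terminals}.

A pair $(s^j,t^{j'})$ is \emph{required} if $j=j'$ and $(s,t)$ is a demand. A path for a required pair is \emph{direct} if it consists of the entry path, a core path of increasing levels, and the exit path. Every required pair has a direct path, and every direct path has exactly $D$ edges.

\begin{lemma}\label{lem:lower}
Let $G$ be a digraph containing $G_0$, or an undirected graph containing $G_0$ with its directions ignored. Suppose that every path of at most $D$ edges for a required pair is direct. Then $d(G)\ge D$ and $\kappa(G,\reach,D)\ge q^6\,\OPT$.
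\end{lemma}

\begin{proof}
Required pairs are at distance $D$, which gives the first claim. Let $\lambda$ preserve the reachabilities with labels in $\{1,\ldots,D\}$. A journey for a required pair $(s^j,t^j)$ is direct, so it uses its $k$th edge at time $k$. It therefore uses each of its core edges $e$ at time $j+\lev(e)$.

Let $E_j$ be the set of core edges $e$ with $j+\lev(e)\in\lambda(e)$. The arcs of $\cN$ all of whose edges lie in $E_j$ form a solution, so $|E_j|\ge q^5\,\OPT$. Different values of $j$ count different labels of each edge. Hence $|\lambda|\ge\sum_j|E_j|\ge q^6\,\OPT$.
\end{proof}

For the upper bounds we start from the following labeling $\lambda_0$ of $G_0$. Fix an optimal solution of $\cN$ that contains all free arcs. Each core edge $e$ of this solution gets the labels $j+\lev(e)$ for $1\le j\le q$. The edges of the entry path of $s^j$ get the labels $1,\ldots,j$ in order. Those of the exit path of $t^j$ get the labels $D_0+j+1,\ldots,D$ in order. Then $\lambda_0$ has a journey for every required pair, and
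\begin{equation}\label{eq:base}
|\lambda_0|\le q^6\,\OPT+O(\nu q^{13}).
\end{equation}

\subsubsection{Directed Acyclic Graphs}

For each pair $(s^j,t^{j'})$ that is not required, add to $G_0$ a \emph{shortcut} arc. It goes from the vertex before $s$ on the entry path of $s^j$ to the vertex after $t$ on the exit path of $t^{j'}$. The result is a DAG, which we call $G_{\mathrm{dag}}$. It has at most $q^{12}$ shortcuts.

\begin{lemma}\label{lem:dag}
The graph $G_{\mathrm{dag}}$ has $O(\nu q^{13})$ vertices and diameter $D$, and
\[
q^6\,\OPT\le\kappa(G_{\mathrm{dag}},\reach,D)\le q^6\,\OPT+O(\nu q^{13}).
\]
\end{lemma}

\begin{proof}
A path from $s^j$ that takes a shortcut enters the exit path of a terminal whose pair with $s^j$ is not required, and it cannot leave that exit path. So all paths for required pairs are direct, and Lemma~\ref{lem:lower} applies.

Extend $\lambda_0$ by giving every core edge $e$ the labels $1+\lev(e)$ and $q+\lev(e)$, and every shortcut the label $q+1$. This adds $O(\nu q^{13})$ labels. Reachabilities inside one entry path, inside one exit path, or inside the core are clearly preserved. A path from an entry path into the core is a journey with the labels $q+\lev(e)$. A path from the core into an exit path is a journey with the labels $1+\lev(e)$.

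It remains to go from a vertex outside the core on the entry path of $s^j$ to a vertex outside the core on the exit path of $t^{j'}$. If $(s^j,t^{j'})$ is required, we use part of its journey in $\lambda_0$. Otherwise we use the shortcut. All labels are at most $D$, so the diameter is at most $D$. The upper bound follows from (\ref{eq:base}).
\end{proof}

\subsubsection{Undirected Graphs}

Now ignore the directions in $G_0$. We must bring all pairs within distance $D$ without giving the required pairs any new route. First add the following internally disjoint paths.
\begin{itemize}
\item For each entry terminal $w$, a \emph{bridge} of $D-q$ edges from $w$ to a new vertex $w^*$.
\item For each such $w$ and each exit terminal $w'$ such that $(w,w')$ is not required, a \emph{connector} of $q$ edges from $w^*$ to $w'$. Every $w^*$ gets at least one connector.
\item A \emph{spoke} of $q$ edges from each entry terminal to a new vertex $c$, and one from each exit terminal to a new vertex $c'$.
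\end{itemize}
Call this graph $G_1$. It has $O(\nu q^{13})$ edges, of which at most $q^{13}$ lie on connectors.

Write $D=2h+1$, and let $\varphi(w)$ be the distance in $G_1$ from $w$ to the nearest terminal. Every vertex of the core, of a bridge, or of a connector lies on a path of at most $D$ edges between two terminals. Every other vertex is within distance $q\le h$ of a terminal. Hence $\varphi\le h$.

Call $w$ a \emph{peak} if none of its neighbors has a larger value of $\varphi$. No terminal is a peak. Add a new vertex $o$, the \emph{hub}, and join it to each peak $w$ by a new path of $h+1-\varphi(w)$ edges. The resulting graph is $G_{\mathrm{und}}$.

\begin{lemma}\label{lem:hub}
The graph $G_{\mathrm{und}}$ is connected and has $O(\nu^2q^{13})$ edges. Every terminal is at distance exactly $h+1$ from $o$, and every other vertex is at distance at most $h$.
\end{lemma}

\begin{proof}
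Consider a path of $G_1$ whose internal vertices are non-terminals of degree 2. Along it, $\varphi$ is the minimum of two linear functions of slopes $1$ and $-1$, so at most two internal vertices are peaks. A connector has no internal peak, because $\varphi(w^*)=q$ and so $\varphi$ increases all the way to $w^*$.

The remaining long paths are the subdivided paid arcs, the entry and exit paths, the bridges, and the spokes. There are $O(\nu q^8)$ of these, and $O(\nu q^8)$ vertices are internal to none of these paths and to no connector. So there are $O(\nu q^8)$ peaks. Each adds at most $h=O(\nu q^5)$ edges.

We claim that $\dist(o,w)=h+1-\varphi(w)$ for every vertex $w$ of $G_1$. Every path from $o$ to $w$ first goes to a peak and then stays in $G_1$, where $\varphi$ changes by at most 1 per edge. This gives the lower bound. For the upper bound, walk from $w$ to neighbors with larger $\varphi$ until a peak is reached, and then go to $o$. The internal vertices of the new paths are at distance less than $h$ from $o$.
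\end{proof}

\begin{lemma}\label{lem:und}
The graph $G_{\mathrm{und}}$ has diameter $D$, and
\[
q^6\,\OPT\le\kappa(G_{\mathrm{und}},\reach,D)\le2q^6\,\OPT+O(\nu^2q^{13}).
\]
\end{lemma}

\begin{proof}
Let $Q$ be a path of at most $D$ edges for a required pair. By Lemma~\ref{lem:hub}, a path between terminals through $o$ has at least $2h+2>D$ edges. So $Q$ lies in $G_1$.

Suppose that $Q$ uses a bridge. Then it contains the whole bridge and an adjacent connector. These already have $D$ edges, so they form all of $Q$. But their ends are not a required pair, a contradiction.

Without the bridges, the only way from the entry terminals to the exit terminals is across the core, so $Q$ has at least $D_0$ core edges. If $Q$ used a connector or a spoke, it would use two of them and have at least $D_0+2q>D$ edges. Hence $Q$ lies in $G_0$. There it must use its own entry and exit paths, which leaves exactly $D_0$ edges for the core. So $Q$ is direct, and Lemma~\ref{lem:lower} applies.

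\medskip
For the upper bound, we first connect the terminals to each other. Start with $\lambda_0$. Label each bridge $1,\ldots,D-q$ towards $w^*$, and each connector $D-q+1,\ldots,D$ away from $w^*$. Label each spoke $1,\ldots,q$ away from its terminal and $q+1,\ldots,2q$ towards it. Now every entry terminal reaches every exit terminal, and terminals of the same kind reach each other. Next, whenever an edge has a label $\tau$, give it also the label $D+1-\tau$. This reverses every journey, so all terminals reach each other.

For the other pairs, take a breadth-first tree rooted at $o$. Give each tree edge between depths $i-1$ and $i$ those of the four labels
\[
h+1-i,\qquad h+i,\qquad h+2-i,\qquad h+1+i
\]
that lie in $\{1,\ldots,D\}$. A non-terminal reaches any vertex by going up to $o$ with the first label and down with the second. A terminal reaches any non-terminal by going up with the third label and down with the fourth.

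Thus all reachabilities are preserved with labels at most $D$, and the diameter is at most $D$. Apart from $\lambda_0$ and its reversal, every edge received $O(1)$ labels. The upper bound follows from (\ref{eq:base}) and Lemma~\ref{lem:hub}.
\end{proof}

The main theorem now follows by comparing the two cases of Theorem~\ref{thm:gap}.

\begin{theorem}[Polynomial Hardness of the Temporal Cost]\label{thm:main}
It is NP-hard to approximate $\kappa(G,\reach,d(G))$ within a factor of $n^{1/40}$, where $n$ is the number of vertices of $G$. This holds for each of the following classes: directed acyclic graphs, connected undirected graphs, and strongly connected digraphs.
\end{theorem}

\begin{proof}
Let $G$ be $G_{\mathrm{dag}}$ or $G_{\mathrm{und}}$. For the third class, replace each edge of $G_{\mathrm{und}}$ by two opposite arcs. This keeps the diameter and multiplies the temporal cost by a factor between 1 and 2. In all cases $G$ is built in polynomial time.

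Write $\kappa=\kappa(G,\reach,d(G))$. By Theorem~\ref{thm:gap} and Lemmas~\ref{lem:dag}--\ref{lem:und}, there is an absolute constant $K\ge1$ such that $n\le K\nu^2q^{13}$ and
\begin{align*}
\kappa&\le K\nu^2q^{13}&&\text{if an exact cover exists,}\\
\kappa&>q^6LC=2\nu q^{13}L&&\text{otherwise.}
\end{align*}
The ratio of these two bounds is at least $L/(K\nu)$, while $n^{1/40}\le K\nu q^{13/40}$. We have
\[
L=q^{13/40}\cdot q^{1/300}\qquad\text{and}\qquad q^{1/300}\ge\nu^{r^2/300}>K^2\nu^2
\]
for large $\nu$. So the ratio exceeds $n^{1/40}$, and an $n^{1/40}$-approximation decides Exact Cover.
\end{proof}

\subsection{Approximating the Cost}\label{sec:approx}

The reduction above relies on journeys that cannot wait. We now show that in undirected graphs a constant fraction of spare time removes the polynomial hardness. The clusters and the induction below are those of~\cite{TZ05,TZ06,HP19}. What we add is a periodic schedule for them.

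\begin{theorem}\label{thm:approx}
For every $0<\varepsilon\le1$ and every integer $k\ge1$ there is a constant $d_0$ with the following property. Every connected undirected graph $G$ with $d(G)\ge d_0$ has a labeling of age at most $(1+\varepsilon)d(G)$ and size $O_{\varepsilon,k}(n^{1+1/k})$ that preserves all reachabilities. A randomized algorithm finds it in expected polynomial time. This is an $O_{\varepsilon,k}(n^{1/k})$-approximation of $\kappa(G,\reach,\alpha)$ for every $\alpha\ge(1+\varepsilon)d(G)$.
\end{theorem}

\begin{proof}
Let $d=d(G)$, $\rho=\lceil48k/\varepsilon\rceil$, $\beta=(\rho+3)^{k-1}$, and $d_0=2\beta/\varepsilon$.

\smallskip
\noindent\emph{Trees.} Let $S_0=V$ and $S_k=\emptyset$. For $0<i<k$, obtain $S_i$ by keeping each vertex of $S_{i-1}$ independently with probability $n^{-1/k}$. For $0\le i<k$ and $w\in S_i$ put
\[
T_i(w)=\{v:\dist(v,w)<\dist(v,S_{i+1})\}.
\]
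By the triangle inequality, $T_i(w)$ contains every shortest path from one of its vertices to $w$. If it is nonempty, it is thus spanned by a shortest-path tree rooted at $w$. Take all these trees, together with a shortest-path forest rooted at each nonempty $S_i$.

For fixed $v$ and $i$, the expected number of $w$ with $v\in T_i(w)$ is at most $n^{1/k}$. For $i<k-1$, list $S_i$ by distance from $v$ and note that every such $w$ precedes the first member of $S_{i+1}$. For $i=k-1$, use $\E|S_{k-1}|=n^{1/k}$. So the trees have at most $2kn^{1+1/k}$ edges in expectation, and we resample until they have at most twice that many. A \emph{hop} is a path in one of the trees between its root and one of its vertices, in either direction.

\smallskip
\noindent\emph{Few hops suffice.} Let $\Delta=\lceil d/\rho^{k-1}\rceil\le2d/\rho^{k-1}$. We claim that if $0\le i<k$ and $\dist(u,v)\le\rho^i\Delta$, then at least one of the following holds.
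\begin{enumerate}
\item[(a)] Some $u$-$v$ walk of at most $(\rho+3)^i$ hops has length at most $\dist(u,v)+12i\rho^{i-1}\Delta$.
\item[(b)] Both $u$ and $v$ are within distance $3\rho^i\Delta$ of $S_{i+1}$.
\end{enumerate}
For $i=0$, either $v\in T_0(u)$ and (a) holds, or $\dist(v,S_1)\le\Delta$ and (b) holds.

For $i>0$, cut a shortest $u$-$v$ path into at most $\rho$ segments of length at most $\rho^{i-1}\Delta$. If all of them satisfy (a) for $i-1$, concatenate their walks. Otherwise let $u'$ be the start of the first segment that fails (a), and let $v'$ be the end of the last one. By induction, their roots $w,w'$ in the forest of $S_i$ are at distance at most $R=3\rho^{i-1}\Delta$ from them. If $w'\in T_i(w)$, go from $u'$ to $v'$ by three hops through $w$ and $w'$, and use the walks of the remaining segments. The three hops lose at most $4R$ in length, so (a) holds. If $w'\notin T_i(w)$, then $\dist(w',S_{i+1})\le\dist(w,w')\le\rho^i\Delta+2R$. So $u$ and $v$ are within distance $2\rho^i\Delta+3R\le3\rho^i\Delta$ of $S_{i+1}$, and (b) holds. This proves the claim.

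For $i=k-1$, case (b) is impossible. Hence any two vertices are joined by a walk of at most $\beta$ hops and of length at most $d+24kd/\rho\le(1+\varepsilon/2)d$.

\smallskip
\noindent\emph{The schedule.} Let $\tau=\lfloor\varepsilon d/(2\beta)\rfloor\ge1$. In each tree, give an edge between depths $j-1$ and $j$ all labels between $1$ and $(1+\varepsilon)d$ that are congruent to $j$ or to $-j$ modulo $\tau$. These are $O(\beta/\varepsilon)$ labels per tree edge. After waiting fewer than $\tau$ steps, any hop can be traversed without further waiting. Each of the walks above is therefore completed by time $(1+\varepsilon/2)d+\beta\tau\le(1+\varepsilon)d$.

Finally, any labeling that preserves the reachabilities of a connected graph uses at least $n-1$ edges, which gives the approximation ratio.
\end{proof}

\section{Conclusions and Further Research}\label{sec:conc}

We have shown that the temporal cost at age $d(G)$ is NP-hard to approximate within a fixed power of $n$, and that the same is true of Directed Steiner Forest. We have not determined the optimal exponent for either problem. For the temporal cost it lies between $1/40$ and $1$, and we do not expect our constant to be tight.

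Our instances have polynomial diameter, and the argument needs one pair of stages for each set of the Exact Cover instance. Whether polynomial NP-hardness holds for constant age remains open. For undirected graphs, Theorems~\ref{thm:main} and~\ref{thm:approx} leave the range between $d(G)$ and $(1+\varepsilon)d(G)$, and it would be interesting to find the amount of spare time at which polynomial hardness disappears. Finally, one may ask for a similar lower bound on the \emph{temporality} of~\cite{MMS19}, the largest number of labels on a single edge, under the same age restriction.

\end{document}
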